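# The BCS critical temperature is the sharp threshold for asymptotic stability of the normal state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nonlinear time-dependent Bogoliubov–de Gennes equation for an infinite Fermi gas in $\mathbb R^3$. For short-range interactions below the Hardy bound, we prove that the normal thermal state is asymptotically stable if and only if the temperature exceeds the BCS critical temperature $T_c$. Above $T_c$, every small Hilbert–Schmidt perturbation scatters and its gap function tends to zero. No regularity or spatial weight is required of the data. Below $T_c$, arbitrarily small smooth perturbations generate a gap of order one in logarithmic time. At $T_c$, asymptotic stability fails.

## 1. Introduction

### 1.1 The problem

Fix $\mu>0$ and $T>0$. On $\mathfrak h=L^2(\mathbb R^3)\oplus L^2(\mathbb R^3)$ put
$$h=-\nabla^2-\mu,\qquad H_0=h\oplus(-h),\qquad f(E)=(1+e^{E/T})^{-1}.$$
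The *normal state* is $\Gamma_T=f(H_0)=g\oplus(1-g)$, where $g=f(h)$.

For operators, $\|\cdot\|_p$ is the norm of the Schatten class $\mathfrak S^p$ and $\|\cdot\|$ is the operator norm. Let $\mathfrak X$ be the real Hilbert space of self-adjoint Hilbert–Schmidt operators on $\mathfrak h$. For $Q\in\mathfrak X$, the pair wave function is the kernel $\alpha$ of the block $Q_{12}$. The gap function and the pairing field are
$$\Delta(x,y)=2V(x-y)\alpha(x,y),\qquad W(Q)=\begin{pmatrix}0&\Delta\\ \Delta^*&0\end{pmatrix}.$$
The Bogoliubov–de Gennes (BdG) equation of BCS theory is
$$i\partial_t\Gamma=[H_0+W(Q),\Gamma],\qquad \Gamma=\Gamma_T+Q. \tag{1}$$
We call $\Gamma$ a *state* if $0\le\Gamma\le1$. As in [8, 9, 12], direct and exchange terms are not part of the model.

Define
$$K^T(p)=\frac{p^2-\mu}{\tanh\frac{p^2-\mu}{2T}},\qquad \lambda(T)=\inf\operatorname{spec}\big(K^T(-i\nabla)+V\big),$$
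and $T_c=\inf\{T>0:\lambda(T)\ge0\}$. This is a static definition. We ask whether $T_c$ also governs the nonlinear dynamics: does a localized pairing fluctuation die out above $T_c$, and can it grow below $T_c$?

We call $\Gamma_T$ *asymptotically stable* if both of the following hold for solutions that are states:

- $\sup_{t\ge0}\|Q(t)\|_2\to0$ as $\|Q(0)\|_2\to0$;
- $\|\Delta(t)\|_2\to0$ as $t\to\infty$ whenever $\|Q(0)\|_2$ is small enough.

### 1.2 Previous results

**Statics.** Hainzl, Hamza, Seiringer and Solovej [12] proved that the normal state minimizes the translation-invariant BCS functional exactly when $T\ge T_c$. They also proved that $T_c>0$ if $V\le0$ and $V\ne0$. Chenn and Sigal [5] studied energetic stability of normal states in magnetic fields.

**BdG dynamics.** Well-posedness at finite particle number is known; see [1]. The closest long-time result at positive density is negative. Frank, Hainzl, Schlein and Seiringer [8] considered translation-invariant states close to equilibrium near $T_c$. They proved that the order parameter does *not* decay, even for $T>T_c$, although the linearized equation predicts decay. So the question cannot be decided by linearization alone.

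**Equations without pairing.** Scattering near homogeneous states of the Hartree equation goes back to Lewin and Sabin [13]. In three dimensions, Chen, Hong and Pavlović [4] treat Hilbert–Schmidt data with Sobolev regularity, for interactions of mean zero. Hadama [11] and Borie, Hadama and Sabin [3] treat general short-range interactions under a Penrose condition, with $\langle\nabla\rangle^{1/2}Q\langle\nabla\rangle^{1/2}\in\mathfrak S^{3/2}$.

A nonlocal mean field, the Hartree–Fock exchange term, was first handled by Collot, Danesi, de Suzzoni and Malézé [7] in dimensions $d\ge4$. Nguyen and You [14] reached $d=3$ for smooth weighted data. Both works require the nonlocal part of the linear response to be small. This is impossible near a pairing transition, where the response has an eigenvalue close to $-1$.

To my knowledge, neither nonlinear asymptotic stability nor nonlinear instability under localized perturbations has been proved for (1).

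### 1.3 The new result

Let $V$ be real and even, and assume
$$|V(r)|\le C\langle r\rangle^{-2\nu}\quad\text{for some }\nu>3/2, \tag{V1}$$
$$\big\||r|^2V\big\|_{L^\infty}<1/4. \tag{V2}$$

**Theorem 1.** *The state $\Gamma_T$ is asymptotically stable if and only if $T>T_c$. More precisely:*

**(a)** *Let $T>T_c$, and let $Q_d\in\mathfrak X$ be block diagonal, of any size. There are $\varepsilon,C>0$, depending on $V,\mu,T,Q_d$, such that $\|Q(0)-Q_d\|_2\le\varepsilon$ implies*
$$\sup_{t\in\mathbb R}\|e^{itH_0}Q(t)e^{-itH_0}-Q_d\|_2+\Big(\int_{\mathbb R}\|\Delta(t)\|_2^2\,dt\Big)^{1/2}\le C\|Q(0)-Q_d\|_2 .$$
*Moreover, there are $Q_\pm\in\mathfrak X$ such that, as $t\to\pm\infty$,*
$$\|Q(t)-e^{-itH_0}Q_\pm e^{itH_0}\|_2\to0,\qquad \|\Delta(t)\|_2\to0 .$$

**(b)** *Let $0<T<T_c$. There are $Q_*\in\mathfrak X$ with Schwartz kernel, constants $c,C>0$, and a sequence $\varepsilon_j\to0^+$ such that each $\Gamma_T+\varepsilon_jQ_*$ is a state, and the solution starting there satisfies*
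$$\max_{0\le t\le C|\log\varepsilon_j|}\|\Delta(t)\|_2\ge c .$$

**(c)** *If $T=T_c>0$, then $\Gamma_T$ is not asymptotically stable.*

**Remarks.**

1. Asymptotic stability is the case $Q_d=0$ of (a). The general case allows a small pairing seed on top of an arbitrarily large unpaired disturbance.
2. There is no conflict with [8], since nonzero translation-invariant perturbations are not Hilbert–Schmidt.
3. Condition (V2) does not involve $T$ or $\mu$. The constant $1/4$ is the largest that excludes two-body bound states. If $-\nabla^2+V$ has a negative eigenvalue, the uniform invertibility proved in Section 4 fails at large total momentum, at every temperature.
4. We impose no symmetry on $\alpha$. The spin-singlet class, where $\alpha(x,y)=\alpha(y,x)$ and $Q_{22}=-\overline{Q_{11}}$, is invariant. If $K^T+V$ has an even ground state, the proofs of (b) and (c) can be run inside this class.
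5. We do not treat the stability of the superconducting state, and we do not derive a time-dependent Ginzburg–Landau equation.

### 1.4 Method and credit

The starting point is the key idea of [7]. To control a nonlocal mean field, one takes as unknown the whole two-point function, in an $L^2$ space in time and position, with the separation $x-y$ as an extra variable. The linear response is then an operator in that variable, with an on-shell part and a principal value part. We apply this idea to $\alpha$ and add two ingredients.

First, we invert the response without assuming that it is small. Its on-shell part forces a real mode of nonzero frequency to vanish on a sphere in momentum space, as in Agmon's proof of the limiting absorption principle. Hardy's inequality then excludes the mode.

Second, we prove a nonlinear estimate for nonlocal fields that uses no derivatives. It builds on the Schatten-class Strichartz method of Frank and Sabin [10] and on the dyadic argument of Christ and Kiselev [6]. Schatten versions of the latter, combined with factorization of the potential, appear in [3].

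## 2. Preliminaries

We have $K^T\ge2T$ and $0<\partial_TK^T\le2$, and $V$ is relatively compact with respect to $K^T$. Thus $\lambda$ is continuous and nondecreasing. Where $\lambda\le0$, it is an eigenvalue and is strictly increasing. Hence
$$\lambda(T)\text{ has the sign of }T-T_c. \tag{2}$$
From now on we write $K=K^T$.

For a time-dependent operator write $\tilde Q(t)=e^{itH_0}Q(t)e^{-itH_0}$. A solution of (1) means a solution of the ordinary differential equation in $\mathfrak X$
$$i\tilde Q'=[\tilde W,\Gamma_T+\tilde Q],\qquad W=W(Q). \tag{3}$$
The right side is continuous in $t$ and locally Lipschitz in $\tilde Q$, because $V$ is bounded.

Given any $W\in C(I;\mathfrak X)$ on an interval $I=[t_0,t_1]$, define unitary operators by
$$i\Omega'=\tilde W\Omega,\quad \Omega(t_0)=1,\qquad U(t)=e^{-itH_0}\Omega(t),\qquad U(t,s)=U(t)U(s)^* .$$
A solution satisfies $\Gamma(t)=U(t,s)\Gamma(s)U(s,t)$. Therefore states remain states, and
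$$\|\tilde Q'(t)\|_2\le2\|\Gamma(0)\|\,\|W(t)\|_2 . \tag{4}$$
By Gronwall's lemma, every datum in $\mathfrak X$ has a unique global solution. The equation is reversible: if $Q(t)$ is a solution, so is $\overline{Q(-t)}$, where the bar conjugates the kernel.

## 3. An estimate for nonlocal fields

In this section $I=[t_0,t_1]$ is compact, and all constants are independent of $I$. For $W:I\to\mathfrak X$ put
$$\|W\|_\pm^2=\int_I\iint\langle x-y\rangle^{\pm2\nu}|W(t,x,y)|^2\,dx\,dy\,dt .$$
These two norms are dual for the pairing $\int_I\operatorname{Tr}(W_1W_2)\,dt$.

Let $\chi_j$, $j\in\mathbb Z^3$, be the indicator of $j+[0,1)^3$. A *factor* is a measurable family of operators $A(t)\ge0$ on $\mathfrak h$ that commute with every $\chi_j$ and satisfy
$$[A]:=\Big(\int_I\|A(t)\|_4^4\,dt\Big)^{1/4}<\infty .$$
The scalar function $a(t,x)=\sum_j\|\chi_jA(t)\|\chi_j(x)$ then satisfies
$$\|a\|_{L^4(I\times\mathbb R^3)}\le[A],\qquad A=aA_1=A_1a\ \text{ with }\|A_1(t)\|\le1. \tag{5}$$

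**Lemma 2.** *If $\|W\|_+<\infty$, then $W(t)=A(t)J(t)A(t)$, where $\|J(t)\|\le1$ and $A$ is a factor with $[A]^2\lesssim\|W\|_+$.*

*Proof.* Fix $t$. Put $W_{jl}=\chi_jW\chi_l$, $M=\sum_{j,l}|W_{jl}|$ and $A=M^{1/2}$. The operator $|W_{jl}|$ acts in $\chi_l\mathfrak h$. Since $2\nu>3$, Cauchy–Schwarz gives
$$\|A\|_4^4=\|M\|_2^2\le\sum_l\Big(\sum_j\|W_{jl}\|_2\Big)^2\lesssim\sum_{j,l}\langle j-l\rangle^{2\nu}\|W_{jl}\|_2^2 .$$
Integrating in $t$ gives the bound on $[A]$. By polar decomposition and $W_{jl}^*=W_{lj}$,
$$|\langle\varphi,W\varphi'\rangle|\le\sum_{j,l}\langle\varphi,|W_{lj}|\varphi\rangle^{1/2}\langle\varphi',|W_{jl}|\varphi'\rangle^{1/2}\le\|A\varphi\|\,\|A\varphi'\| .$$
Hence $W=AJA$ for a contraction $J$. We may take $J$ to be the weak limit of $(A+\epsilon)^{-1}W(A+\epsilon)^{-1}$ as $\epsilon\to0^+$, which is measurable in $t$. ∎

For factors $A,B$, define $S_A:\mathfrak h\to L^2(I;\mathfrak h)$ and an operator $G_{A,B}$ on $L^2(I;\mathfrak h)$ by
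$$(S_A\varphi)(t)=A(t)e^{-itH_0}\varphi,\qquad (G_{A,B}u)(t)=\int_{t_0}^tA(t)e^{-i(t-s)H_0}B(s)u(s)\,ds .$$

**Lemma 3.** *We have $\|G_{A,B}\|_4\lesssim[A][B]$ and $\|S_A\|_8\lesssim[A]$.*

*Proof.* The part of $G_{A,B}$ with $0<t-s\le1$ has squared Hilbert–Schmidt norm at most
$$\iint_{0<t-s\le1}\|A(t)\|_4^2\|B(s)\|_4^2\,ds\,dt\le[A]^2[B]^2 .$$

For $R=1,2,4,\dots$, let $G_R$ have kernel $1_{R<t-s\le2R}\,e^{-i(t-s)H_0}$. Then $\|G_R\|\le R$, and the space-time kernel of $G_R$ is bounded by $CR^{-3/2}$. For scalar functions $a,b$ on $I\times\mathbb R^3$ it follows that
$$\|aG_Rb\|\le R\|a\|_{L^\infty}\|b\|_{L^\infty},\qquad \|aG_Rb\|_2\lesssim R^{-3/2}\|a\|_{L^2}\|b\|_{L^2}.$$
Complex interpolation gives $\|aG_Rb\|_4\lesssim R^{-1/4}\|a\|_{L^4}\|b\|_{L^4}$. Using (5) and summing over $R$ proves the first bound. The second follows from $S_AS_A^*=G_{A,A}+G_{A,A}^*$. ∎

For $Z:I\to\mathfrak S^2$, let $|Z|_{\rm var}$ be the infimum of $\|\varrho\|_{L^1(I)}^{1/2}$ over all $\varrho\ge0$ such that
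$$\|Z(t)-Z(s)\|_2^2\le\int_s^t\varrho\qquad\text{for all }s<t .$$
Define $(S_{A,Z}\varphi)(t)=A(t)e^{-itH_0}Z(t)\varphi$.

**Lemma 4.** *We have $\|S_{A,Z}-S_AZ(t_0)\|_{8/5}\lesssim[A]\,|Z|_{\rm var}$.*

*Proof.* By homogeneity assume $[A]=\|\varrho\|_{L^1}=1$. The measure $(\|A(t)\|_4^4+\varrho(t)+|I|^{-1})\,dt$ has mass $3$. Cut $I$ into $2^n$ intervals of equal mass; these partitions are nested. On each interval, let $Z_n$ equal the value of $Z$ at the left endpoint. Then $Z_0=Z(t_0)$ and $Z_n\to Z$ uniformly, so $S_{A,Z_n}\to S_{A,Z}$ in operator norm.

On an interval $I'$ of generation $n$, the difference $Z_n-Z_{n-1}$ is a constant $Z_{I'}$ with $\|Z_{I'}\|_2\lesssim2^{-n/2}$. Also $[1_{I'}A]\lesssim2^{-n/4}$. Lemma 3 and Hölder's inequality give
$$\|S_{1_{I'}A}Z_{I'}\|_{8/5}\lesssim2^{-3n/4}.$$

These $2^n$ operators have mutually orthogonal ranges. For such operators, $\|\sum R_i\|_p^p\le\sum\|R_i\|_p^p$ when $1\le p\le2$, by interpolation between $p=1$ and $p=2$. Thus
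$$\|S_{A,Z_n}-S_{A,Z_{n-1}}\|_{8/5}\lesssim2^{5n/8}\,2^{-3n/4}=2^{-n/8},$$
which is summable. ∎

For $X_0\in\mathfrak S^2$ define the seminorm
$$\theta_I(X_0)=\sup_{[A]\le1}\|S_AX_0\|_{8/5}.$$
Lemma 3 gives $\theta_I(X_0)\lesssim\|X_0\|_2$.

**Proposition 5.** *There is $\eta_0\in(0,1]$ with the following property. Let $W,X\in C(I;\mathfrak X)$ with $\|W\|_+\le\eta_0$. Put $Q_1(t)=e^{-itH_0}X(t)e^{itH_0}$ and*
$$Y(t)=-i\int_{t_0}^tU(t,s)[W(s),Q_1(s)]U(s,t)\,ds .$$
*Then*
$$\|Y\|_-+\sup_I\|Y(t)\|_2\lesssim\|W\|_+\Big(\theta_I(X(t_0))+|X|_{\rm var}+\|W\|_+\|X(t_0)\|_2\Big). \tag{6}$$

*Proof.* Write $W=AJA$ as in Lemma 2. Define $S_B^U$ and $G^U_{B,A}$ like $S_B$ and $G_{B,A}$, with $U(t)$ and $U(t,s)$ in place of the free propagators. They are bounded because $I$ is compact. Duhamel's formula gives
$$S^U_B=S_B-iG_{B,A}JS^U_A,\qquad G^U_{B,A}=G_{B,A}-iG_{B,A}JG^U_{A,A}.$$
Choose $\eta_0$ so that $\|G_{A,A}\|\le1/2$. Taking first $B=A$ and then a general factor $B$, we obtain
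$$\|S^U_B\|_8\lesssim[B],\qquad \|G^U_{B,A}\|_4\lesssim[B][A]. \tag{7}$$

For $I'=[s,t]$ we have $\Omega(t)-\Omega(s)=-iS_{1_{I'}A}^*JS^U_{1_{I'}A}$. Hence
$$\|\Omega(t)-\Omega(s)\|^2\lesssim\int_s^t\|A(\tau)\|_4^4\,d\tau .$$
So $Z=X\Omega$ satisfies $|Z|_{\rm var}\lesssim|X|_{\rm var}+\|W\|_+\|X(t_0)\|_2$. Let $\Xi$ denote the bracket in (6). Lemma 4 gives
$$\|S_{A,Z}\|_{8/5}\lesssim[A]\,\Xi,\qquad\text{where }(S_{A,Z}\varphi)(s)=A(s)Q_1(s)U(s)\varphi. \tag{8}$$

Now take a test field $W_1$ with $\|W_1\|_+\le1$, and factor it as $W_1=BJ_1B$. By self-adjointness and cyclicity of the trace,
$$\begin{aligned}\int_I\operatorname{Tr}(W_1Y)\,dt&=2\operatorname{Im}\iint_{s<t}\operatorname{Tr}\big[U(t)^*W_1(t)U(t,s)W(s)Q_1(s)U(s)\big]\,ds\,dt\\&=2\operatorname{Im}\operatorname{Tr}\big[(S^U_B)^*J_1\,G^U_{B,A}\,J\,S_{A,Z}\big].\end{aligned}$$
The operator integral converges in trace norm, since $W$ and $W_1$ are Hilbert–Schmidt. As $\frac18+\frac14+\frac58=1$, estimates (7) and (8) bound the last trace by $C[B]^2[A]^2\,\Xi$. Duality gives the estimate for $\|Y\|_-$.

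Finally, $U(t)^*Y(t)U(t)$ is the sum of $-i(S^U_A)^*1_{[t_0,t]}JS_{A,Z}$ and its adjoint. Hence $\|Y(t)\|_2\lesssim[A]^2\,\Xi$. ∎

## 4. The linear pair response

Write a pair kernel in the variables $(x+y)/2$ and $r=x-y$. Take the Fourier transform in the first variable, with dual variable $P$, and let $k=-i\nabla_r$. Put
$$e_\pm=|k\pm P/2|^2-\mu,\qquad \tau_\pm=\tanh(e_\pm/2T).$$
The maps $E:\alpha\mapsto h\alpha+\alpha h$ and $m:\alpha\mapsto\alpha-g\alpha-\alpha g$ become the multipliers
$$E_P=e_++e_-=2k^2+\tfrac12P^2-2\mu,\qquad m_P=f(-e_-)-f(e_+)=\tfrac12(\tau_++\tau_-).$$
Note that $|m_P|\le1$ and $[W,\Gamma_T]_{12}=m\Delta$.

In the linearization of (1), the diagonal blocks evolve freely, and $i\partial_t\alpha=L\alpha$, where $L$ has fibers
$$L_P=E_P+2m_PV=2m_P(K_P+V),\qquad K_P=\frac{E_P}{2m_P}.$$
The quotient $m_P/E_P$ is a divided difference of $-f$. So $K_P$ is continuous and $K_P\ge2T$. For fixed $P$ we have $K_P\asymp\langle k\rangle^2$, and $K_0=K$.

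We need an elementary inequality that also underlies the entropy bound in [9]. With $K_\pm=e_\pm/\tau_\pm=K(k\pm P/2)$,
$$K_P-\frac{K_++K_-}2=\frac{(K_+-K_-)(\tau_+^2-\tau_-^2)}{2(\tau_++\tau_-)^2}\ge0,$$
because both $e/\tanh(e/2T)$ and $\tanh^2(e/2T)$ increase with $|e|$. Each $K_\pm+V$ is unitarily equivalent to $K+V$. Therefore
$$K_P+V\ge\lambda(T)\qquad\text{for all }P. \tag{9}$$

Let $w=\langle r\rangle^{-\nu}\in L^2\cap L^\infty$ and $v=2V/w^2\in L^\infty$. Set $m_\infty=1$. For $P\in\mathbb R^3\cup\{\infty\}$ and $\operatorname{Im}\zeta\ge0$ define
$$F(\zeta,P)=i\int_0^\infty e^{i\zeta t}\,we^{-2itk^2}m_Pwv\,dt=w\frac{m_P}{2k^2-\zeta-i0}wv .$$
For finite $P$ we always write $z=\zeta+P^2/2-2\mu$, so that $2k^2-\zeta=E_P-z$.

**Lemma 6.** *The operator $F(\zeta,P)$ is compact on $L^2(\mathbb R^3)$ and holomorphic in $\operatorname{Im}\zeta>0$. With $F(\infty,P)=0$, it is norm continuous on the compact space $(\overline{\mathbb C_+}\cup\{\infty\})\times(\mathbb R^3\cup\{\infty\})$.*

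*Proof.* The symbol of $g$ is Schwartz, so $m_P$ is bounded on $L^1$ uniformly in $P$. The dispersive estimate gives
$$\|we^{-2itk^2}m_Pw\|\lesssim\langle t\rangle^{-3/2}. \tag{10}$$
For $t>0$ this operator is Hilbert–Schmidt, and it is norm continuous in $P\in\mathbb R^3$.

It is also continuous at $P=\infty$. Indeed, the kernel of $e^{-2itk^2}g(k\pm P/2)$ has modulus $|g_t(r-r'\pm2tP)|$ for a Schwartz function $g_t$. After multiplication by $w(r)w(r')$, it tends to zero in $L^2$ as $|P|\to\infty$.

By (10) and dominated convergence, the operators in (10) form a continuous family in $L^1_t$, indexed by a compact set of $P$. The Riemann–Lebesgue lemma, which is uniform on compact subsets of $L^1$, completes the proof. ∎

If $L_P\psi=z\psi$ with $\psi\in H^2$ and $\operatorname{Im}z\ge0$, then
$$F(\zeta+i\epsilon,P)\,w\psi=-w\frac{E_P-z}{E_P-z-i\epsilon}\psi\longrightarrow-w\psi .$$
Thus $w\psi\in\ker(1+F(\zeta,P))$. For $\operatorname{Im}\zeta>0$, every element $u$ of the kernel arises in this way, with $\psi=-m_P(2k^2-\zeta)^{-1}wvu$. For $P=\infty$ and $\operatorname{Im}\zeta>0$, the kernel is trivial because $2k^2+2V$ is self-adjoint.

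The next lemma treats real $\zeta$ and holds at every temperature.

**Lemma 7.** *Let $\zeta\in\mathbb R$ and $(1+F(\zeta,P))u=0$. Put $\psi=u/w$ and $\phi=wvu=2V\psi$.*

1. *If $\zeta\le0$, or if $\hat\phi$ vanishes on the sphere $2k^2=\zeta$, then $u=0$.*
2. *If $u\ne0$, then $P$ is finite, $z=0$, and $\psi\in\ker(K_P+V)$.*

*Proof.* We have $\hat\phi\in H^\nu$, so $\hat\phi$ is continuous and belongs to $H^1$. Put $\kappa=\sqrt{\max(\zeta,0)/2}$.

(1) The function $\rho\mapsto\rho\hat\phi(\rho\vartheta)$, $\vartheta\in S^2$, vanishes at $\rho=\kappa$. Apply the one-dimensional Hardy inequality on each side of $\kappa$ and integrate over $\vartheta$. This gives
$$\int\frac{|\hat\phi(k)|^2}{(|k|-\kappa)^2}\,dk\le4\int_{S^2}\int_0^\infty|\partial_\rho(\rho\hat\phi)|^2\,d\rho\,d\vartheta=4\int|\partial_\rho\hat\phi|^2\,dk\le4\big\||r|\phi\big\|_{L^2}^2 .$$
Let $\psi_\epsilon=-m_P(2k^2-\zeta-i\epsilon)^{-1}\phi$. We have
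$$\frac{|k|\,|m_P|}{|2k^2-\zeta-i\epsilon|}\le\frac1{2\,\big||k|-\kappa\big|}.$$
The three-dimensional Hardy inequality now yields
$$\big\||r|^{-1}\psi_\epsilon\big\|_{L^2}\le2\|\nabla\psi_\epsilon\|_{L^2}\le2\big\||r|\phi\big\|_{L^2}.$$
Since $w\psi_\epsilon\to u$ in $L^2$, Fatou's lemma shows that $|r|^{-1}\psi\in L^2$ and
$$\big\||r|^{-1}\psi\big\|_{L^2}\le4\big\||r|^2V\big\|_{L^\infty}\big\||r|^{-1}\psi\big\|_{L^2}.$$
By (V2), $\psi=0$.

(2) By (1) we may assume $\zeta>0$. The number $\langle vu,Fu\rangle=-\langle vu,u\rangle$ is real, so
$$0=\lim_{\epsilon\to0^+}\operatorname{Im}\int\frac{m_P|\hat\phi|^2}{2k^2-\zeta-i\epsilon}\,dk=\frac{\pi}{4\kappa}\int_{|k|=\kappa}m_P|\hat\phi|^2\,dS .$$
On this sphere $m_P=z/(2K_P)$ for finite $P$, while $m_\infty=1$. Unless $P$ is finite and $z=0$, the weight has a strict sign. Then $\hat\phi$ vanishes on the sphere, and (1) gives $u=0$.

If $z=0$, then $m_P/(E_P-i\epsilon)\to1/(2K_P)$ boundedly almost everywhere. Hence $\psi=-K_P^{-1}V\psi\in H^2$. ∎

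For $u\in L^2(I;L^2(\mathbb R^6))$ define
$$(\mathcal Ku)(t)=i\int_{t_0}^twe^{-i(t-s)E}m\,wv\,u(s)\,ds .$$

**Proposition 8.** *Let $b\ge0$. Suppose $1+F(\zeta,P)$ is injective for all $\operatorname{Im}\zeta\ge b$ and $P\in\mathbb R^3\cup\{\infty\}$. Then, uniformly in $I$,*
$$\|e^{-bt}u\|_{L^2(I;L^2)}\lesssim\|e^{-bt}(1+\mathcal K)u\|_{L^2(I;L^2)} .$$
*If $T>T_c$, the hypothesis holds with $b=0$.*

*Proof.* By Lemma 6, the Fredholm alternative and compactness, $(1+F)^{-1}$ is uniformly bounded for $\operatorname{Im}\zeta\ge b$. It is holomorphic in the interior.

Take $t_0=0$ and fix $P$. The Laplace transform identifies $e^{bt}L^2(\mathbb R_+;L^2)$ with the Hardy space of $\{\operatorname{Im}z>b\}$. It turns $1+\mathcal K$ into multiplication by $1+F$. So $1+\mathcal K$ has an inverse that is bounded uniformly in $P$ and commutes with right time shifts. In particular, the inverse preserves the functions that vanish on $I$. The bound therefore restricts to $I$. Now integrate in $P$.

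Let $T>T_c$. By (2) and (9), $K_P+V\ge\lambda(T)>0$. Lemma 7 gives injectivity for real $\zeta$. If $L_P\psi=z\psi$ with $\psi\ne0$, put $\xi=(K_P+V)\psi$. Then
$$z\langle\xi,\psi\rangle=2\langle\xi,m_P\xi\rangle\in\mathbb R,\qquad \langle\xi,\psi\rangle>0 .$$
Hence $z$ is real, which gives injectivity for $\operatorname{Im}\zeta>0$. ∎

Finally, (10) with $m_\infty=1$ and a $TT^*$ argument give the Kato smoothing estimates
$$\|we^{-itE}\alpha\|_{L^2(\mathbb R;L^2)}\lesssim\|\alpha\|_2,\qquad \Big\|\int_s^te^{i\tau E}wu(\tau)\,d\tau\Big\|_2^2\lesssim\int_s^t\|u(\tau)\|_2^2\,d\tau. \tag{11}$$

## 5. Above $T_c$: proof of (a)

By reversibility it suffices to consider $t\ge0$. Let $Q$ be a solution, $W=W(Q)$, and $I=[t_0,t_1]$. Put
$$\omega=\|W\|_+,\qquad d=\|\tilde Q(t_0)-Q_d\|_2 .$$
The number $\omega$ is finite by (V1). Since $Q_d$ is block diagonal, $\|\alpha(t_0)\|_2\le d$. Define
$$X(t)=\tilde Q(t_0)-i\int_{t_0}^t[\tilde W(s),\Gamma_T]\,ds .$$
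The integrand is off-diagonal, with upper entry $e^{isE}m\Delta(s)$. Since $m$ commutes with $E$ and $\|m\|\le1$, estimate (11) gives $|X|_{\rm var}\lesssim\omega$.

By (3) and Duhamel's formula, $Q=Q_1+Y$, with $Q_1$ and $Y$ as in Proposition 5. Take the upper off-diagonal entry and put $u=w\alpha$, so that $\Delta=wvu$. We get
$$(1+\mathcal K)u=we^{-i(t-t_0)E}\alpha(t_0)+wY_{12}.$$
Proposition 8 and (11) give $\omega\lesssim d+\|Y\|_-$. If $\omega\le\eta_0$ and $d\le1$, Proposition 5 now yields
$$\omega\le C_0d+C_0\,\omega\Big(\theta_I(Q_d)+d+\omega(1+\|Q_d\|_2)\Big), \tag{12}$$
$$\sup_{t\in I}\|\tilde Q(t)-\tilde Q(t_0)\|_2\le C_0\,\omega\,(1+\|Q_d\|_2), \tag{13}$$
with $C_0$ independent of $I$ and $Q_d$.

We claim that $[0,\infty)$ can be cut into finitely many intervals such that $\theta_I(Q_d)\le1/(4C_0)$ for every compact $I$ contained in one of them. Since $\theta_I\lesssim\|\cdot\|_2$, it suffices to obtain arbitrarily small bounds of this kind for $|\varphi\rangle\langle\varphi'|$ with $\varphi$ Schwartz. By (5),
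$$\theta_I(|\varphi\rangle\langle\varphi'|)\le\|e^{-itH_0}\varphi\|_{L^4(I\times\mathbb R^3)}\|\varphi'\| .$$
The claim follows because $\|e^{-itH_0}\varphi\|_{L^4}^4\lesssim\langle t\rangle^{-3}$ is integrable.

Let $t_0$ be the left endpoint of one of these intervals. If $d=0$, the solution is block diagonal and evolves freely. Otherwise, for $d$ small, (12) shows that $\omega\le4C_0d$ implies $\omega\le2C_0d$. Since $\omega$ is continuous in $t_1$ and vanishes at $t_1=t_0$, we get $\omega\le2C_0d$ on the whole interval.

By (13), $\|\tilde Q(t)-Q_d\|_2$ grows by at most a fixed factor on that interval. Iterating over the finitely many intervals proves the estimate in (a) when $\varepsilon$ is small. It also shows that $\|W\|_+$ is finite on $[0,\infty)$.

Consequently $\omega\to0$ as $t_0\to\infty$, uniformly in $t_1$. By (13), $\tilde Q(t)$ converges in $\mathfrak X$ to some $Q_+$. Finally, $we^{-itE}\to0$ strongly, by (10) and density. Thus $\|\Delta(t)\|_2\to0$. ∎

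## 6. Below $T_c$: proof of (b)

We use the invariant subspace theorem of Pontryagin and Krein [2, Chapter IX]. *Let a complex Hilbert space carry a Hermitian form given by a bounded, invertible, self-adjoint operator whose negative spectral subspace has finite dimension $n\ge1$. Then every bounded bijection preserving the form has an $n$-dimensional invariant subspace.*

**Lemma 9.** *If $T<T_c$, then $L_0$ has an eigenvalue with positive imaginary part.*

*Proof.* Put $\mathcal B=K+V$ and $\mathcal N=\ker\mathcal B$. Let $\mathfrak b$ be the form of $\mathcal B$ on $H^1$. The operator $K^{-1/2}VK^{-1/2}$ is compact and $\lambda(T)<0$. So $\mathcal N$ is finite-dimensional, and $(H^1/\mathcal N,\mathfrak b)$ satisfies the hypothesis of the theorem.

For $\Lambda>2\|V\|_{L^\infty}$, the operator
$$\mathcal C=(L_0+i\Lambda)(L_0-i\Lambda)^{-1}=1+2i\Lambda(L_0-i\Lambda)^{-1}$$
is a bounded bijection of $H^1$ and equals $-1$ on $\mathcal N$. For $\psi\in H^1$ put $\varphi=(L_0-i\Lambda)^{-1}\psi$. Then $\varphi\in H^2$, $L_0\varphi\in H^1$, and
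$$\mathfrak b(L_0\varphi,\varphi)=2\langle m_0\mathcal B\varphi,\mathcal B\varphi\rangle\in\mathbb R .$$
It follows that $\mathfrak b(\mathcal C\psi,\mathcal C\psi)=\mathfrak b(\psi,\psi)$.

The theorem gives a finite-dimensional space $\mathcal N'\supsetneq\mathcal N$ that is invariant under $\mathcal C$. The injective operator $(L_0-i\Lambda)^{-1}$ maps $\mathcal N'$ onto itself. Hence $\mathcal N'\subset H^2$ and $L_0\mathcal N'\subset\mathcal N'$. Taking an eigenvector in $\mathcal N'/\mathcal N$, we find
$$L_0\psi=z\psi+\psi_0,\qquad \psi\notin\mathcal N,\quad \psi_0\in\mathcal N .$$

Suppose $z=0$. Then $\psi_0=2m_0\mathcal B\psi$, so
$$\phi:=2V\psi_0=-2K\psi_0=-4(k^2-\mu)\mathcal B\psi .$$
Thus $\hat\phi$ is continuous and $\hat\phi/(k^2-\mu)\in L^2$. This forces $\hat\phi=0$ on the sphere $k^2=\mu$. Since $w\psi_0\in\ker(1+F(2\mu,0))$, Lemma 7(1) gives $\psi_0=0$. But then $\mathcal B\psi=0$, a contradiction.

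Hence $z\ne0$, and $\psi+\psi_0/z$ is an eigenvector of $L_0$. Lemma 7(2) shows that $z$ is not real. Since $L_0$ commutes with complex conjugation, $\bar z$ is also an eigenvalue. ∎

Let $\sigma$ be the supremum of the imaginary parts of the eigenvalues of all the $L_P$. Then $0<\sigma\le2\|V\|_{L^\infty}$. Put $a=3\sigma/4$ and $b=5\sigma/4$, so that $b<2a$. Let $\mathcal L_t$ be the linearized flow on $\mathfrak X$.

**Upper bound.** A solution of the linearized equation satisfies $(1+\mathcal K)w\alpha=we^{-itE}\alpha(0)$. Proposition 8 gives $\|e^{-bt}w\alpha\|_{L^2(\mathbb R_+;L^2)}\lesssim\|\alpha(0)\|_2$. By Duhamel's formula, $\|\alpha(t)\|_2\le\|\alpha(0)\|_2+C\int_0^t\|w\alpha(s)\|_2\,ds$. Therefore
$$\|\mathcal L_t\|\lesssim e^{bt}\qquad(t\ge0). \tag{14}$$

**A growing wave packet.** Choose an eigenvalue $z_0$ of some $L_{P_0}$ and a number $a'$ with $a<a'<\operatorname{Im}z_0$. The eigenvalue is isolated, by the analytic Fredholm theorem. Surround it by a small circle in $\{\operatorname{Im}z>a'\}$.

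The difference $L_P-L_{P_0}$ is bounded and tends to zero as $P\to P_0$. So the Riesz projections $\Pi_P$ for this circle are defined and continuous near $P_0$. The contour formula gives $\|e^{itL_P}\Pi_P\|\lesssim e^{-a't}$ for $t\ge0$.

Choose $\varphi$ with $\hat\varphi\in C_c^\infty$ and $\Pi_{P_0}\varphi\ne0$. From $\Pi_P\varphi=e^{itL_P}\Pi_Pe^{-itL_P}\varphi$ we obtain $\|e^{-itL_P}\varphi\|\gtrsim e^{a't}$ for $P$ near $P_0$.

Let $Q_*$ be off-diagonal with $\hat\alpha_*(P,k)=\chi(P)\hat\varphi(k)$. Here $\chi\in C_c^\infty$ is supported near $P_0$ and normalized so that $\|Q_*\|_2=1$. Then
$$n(t):=\|\mathcal L_tQ_*\|_2\gtrsim e^{a't}.$$
The operator $Q_*$ involves only bounded momenta, on which $\Gamma_T$ is bounded away from $0$ and $1$. Hence $\Gamma_T+\varepsilon Q_*$ is a state for small $\varepsilon$.

**Nonlinear growth.** This step is a standard bootstrap. Put
$$N(t)=\max_{0\le s\le t}e^{a(t-s)}n(s),$$
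so that $N(s)\le e^{-a(t-s)}N(t)$ for $s\le t$. Since $e^{-at}n(t)$ is unbounded, there are $t_j\to\infty$ with $N(t_j)=n(t_j)$. For a small fixed $\delta\in(0,1)$ set $\varepsilon_j=\delta/N(t_j)$. Then $\varepsilon_j\to0$ and $t_j\le a^{-1}|\log\varepsilon_j|$.

Let $Q(0)=\varepsilon_jQ_*$ and $t\le t_j$. As long as $\|Q(s)\|_2\le2\varepsilon_jN(s)$ on $[0,t]$, Duhamel's formula and (14) give
$$\|Q(t)-\varepsilon_j\mathcal L_tQ_*\|_2\le C\int_0^te^{b(t-s)}\|Q(s)\|_2^2\,ds\le C_1\varepsilon_j^2N(t)^2\le\tfrac14\varepsilon_jN(t),$$
provided $C_1\delta\le1/4$. By continuity, these bounds hold on all of $[0,t_j]$.

Thus $\|Q(t_j)\|_2\ge3\delta/4$. With $\ell=a^{-1}\log8$ and $j$ large, we also have $\|Q(t_j-\ell)\|_2\le\delta/4$. By (4), $\|\Delta(t)\|_2\ge\delta/(6\ell)$ for some $t\in[t_j-\ell,t_j]$. ∎

## 7. At $T_c$: proof of (c)

We construct states at a fixed distance from $\Gamma_T$ whose relative free energy tends to zero. If their gaps decayed, time reversal would contradict stability.

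### 7.1 The relative free energy

For $D\in\mathfrak X$ put $q(D)=f(H_0+D)-f(H_0)$. Write $f'(E)=\int e^{isE}\beta(s)\,ds$ with $\beta$ Schwartz. Duhamel's formula shows that $q:\mathfrak X\to\mathfrak X$ is $C^1$, with
$$q'(D)B=\int\beta(s)\int_0^1e^{i\tau s(H_0+D)}Be^{i(1-\tau)s(H_0+D)}\,d\tau\,ds .$$
In particular,
$$\|q'(D)-q'(0)\|_{\mathfrak X\to\mathfrak X}\lesssim\|D\|, \tag{15}$$
where the norm on the right is the operator norm.

The formula identifies $q'(D)$ as the function $(f(x)-f(y))/(x-y)$ of the commuting self-adjoint operators of left and right multiplication by $H_0+D$. So $q'(D)$ is symmetric and $-1/(4T)\le q'(D)\le0$. Hence $q=-\nabla\Phi$ for a convex function $\Phi$ with $\Phi(0)=0$ and $1/(4T)$-Lipschitz gradient. Define
$$\mathcal E(D)=-\operatorname{Tr}(Dq(D))-\Phi(D).$$
This plays the role of $T$ times the relative entropy.

A convex function with $M$-Lipschitz gradient satisfies
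$$\Phi(0)\ge\Phi(D)-\langle\nabla\Phi(D),D\rangle+\frac1{2M}\|\nabla\Phi(D)-\nabla\Phi(0)\|_2^2 .$$
Also $\mathcal E'(D)B=-\operatorname{Tr}(D\,q'(D)B)$. Together with (15), these facts give
$$\mathcal E(D)\ge2T\|q(D)\|_2^2,\qquad \mathcal E(D)=-\tfrac12\operatorname{Tr}(Dq(D))+O(\|D\|\,\|D\|_2^2). \tag{16}$$

**Lemma 10.** *If $Q$ solves (1) with $Q(0)=q(D_0)$, then $Q(t)=q(D(t))$ for some $D(t)\in\mathfrak X$, and*
$$\mathcal F=\mathcal E(D(t))+\tfrac12\operatorname{Tr}\big(W(Q(t))Q(t)\big)$$
*is constant.*

*Proof.* First let $W\in C^1([0,t_1];\mathfrak X)$ be a prescribed field, and let $Q$ solve the linear equation (3) for this field. Put
$$D(t)=W(t)+U(t)\Big(D_0-W(0)-\int_0^tU(s)^*\dot W(s)U(s)\,ds\Big)U(t)^* .$$

Assume for now that $W=\Pi W\Pi$, where $\Pi=1_{|H_0|\le R}$. Differentiation gives $i\tilde D'=[\tilde W,H_0+\tilde D]$. By the description of $q'$ above,
$$i\,\partial_tq(\tilde D)=[\tilde W,f(H_0+\tilde D)].$$
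Uniqueness gives $Q=q(D)$. In particular $[H_0,Q]=-[D,\Gamma]\in\mathfrak S^2$.

Since $\mathcal E(D)=\mathcal E(\tilde D)$, we compute
$$\frac d{dt}\mathcal E(D)=i\operatorname{Tr}(D[W,\Gamma]),\qquad \frac d{dt}\operatorname{Tr}(WQ)=\operatorname{Tr}(\dot WQ)+i\operatorname{Tr}(W[D,\Gamma]).$$
The commutator terms cancel by cyclicity. Hence
$$\Big[\mathcal E(D)+\operatorname{Tr}(WQ)\Big]_0^t=\int_0^t\operatorname{Tr}(\dot WQ)\,ds. \tag{17}$$
For general $W\in C^1$, the fields $\Pi W\Pi$ converge to $W$ in $C^1([0,t_1];\mathfrak X)$ as $R\to\infty$. Both $Q=q(D)$ and (17) pass to the limit.

Now consider the nonlinear solution. We have $[H_0,Q(0)]=-[D_0,\Gamma(0)]\in\mathfrak S^2$, so $Q(0)$ is in the domain of the free generator on $\mathfrak X$. For a semilinear equation with a $C^1$ nonlinearity, such data give $C^1$ solutions [15, Theorem 6.1.5]. Thus (17) applies with $W=W(Q)$. The linear map $Q\mapsto W(Q)$ is symmetric on $\mathfrak X$, so $\operatorname{Tr}(\dot WQ)=\frac12\frac d{dt}\operatorname{Tr}(WQ)$. ∎

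### 7.2 Failure of asymptotic stability

Let $T=T_c$. By (2) there is a normalized $\psi_0\in H^2$ with $(K+V)\psi_0=0$. Fix a Schwartz function $\chi$ with $\|\chi\|_{L^2}=1$, and fix $\delta>0$. Let $Q^\eta\in\mathfrak X$ be off-diagonal with
$$\alpha^\eta(x,y)=\delta\,\eta^{3/2}\chi\big(\eta(x+y)/2\big)\,\psi_0(x-y).$$
Then $\|Q^\eta\|_2=\sqrt2\,\delta$. Put $D^\eta=W(Q^\eta)$. Since $V\psi_0\in L^1$, the Schur test gives $\|D^\eta\|=O(\eta^{3/2})$, while $\|D^\eta\|_2$ stays bounded.

The operator $q'(0)D^\eta$ is off-diagonal, with upper entry $-K_P^{-1}V\alpha^\eta$. As $P\to0$, the uniformly bounded operators $K_P^{-1}$ converge strongly to $K^{-1}$. Moreover $-K^{-1}V\psi_0=\psi_0$. With (15), this gives
$$q(D^\eta)=Q^\eta+o(1)\quad\text{in }\mathfrak X\qquad(\eta\to0).$$

Let $Q(t)$ be the solution starting from the state $f(H_0+D^\eta)$. By (16), its free energy is
$$\mathcal F^\eta=-\tfrac12\operatorname{Tr}(D^\eta Q^\eta)+\tfrac12\operatorname{Tr}(W(Q^\eta)Q^\eta)+o(1)=o(1).$$
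Lemma 10, (16) and Young's inequality give, for all $t$,
$$T\|Q(t)\|_2^2\le\mathcal F^\eta+C\|\Delta(t)\|_2^2 .$$

Suppose $\Gamma_T$ were asymptotically stable. For $\delta$ small and fixed, we would have $\|\Delta(t)\|_2\to0$ for every small $\eta$. So there would be times $t_\eta$ with $\|Q(t_\eta)\|_2\to0$ as $\eta\to0$.

The reversed solutions $\overline{Q(t_\eta-t)}$ also correspond to states. Their initial norms tend to zero, yet at time $t_\eta$ their norms equal $\sqrt2\,\delta+o(1)$. This contradicts the first condition in the definition of asymptotic stability, and completes the proof of Theorem 1. ∎
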